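\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Que}{Question}
\newtheorem{Thm}{Theorem}
\newtheorem{Corl}{Corollary}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Def}[Lm]{Definition}
\newtheorem{Prop}[Lm]{Proposition}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\cO{\mathcal O}
\def\id{\mathrm{id}}
\def\Diff{\mathrm{Diff}}
\def\Leb{\mathrm{Leb}}
\def\bfe{\mathbf e}

\title{Robust physical measures with zero Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of sufficiently large dimension and let $r\le\infty$ be sufficiently large. We construct a non-empty open subset of $\Diff^r(M)$ in which every diffeomorphism has a physical measure all of whose Lyapunov exponents vanish. The measure is carried by an adding machine and its basin contains a ball of almost full volume. This answers both parts of a question of Shub and Wilkinson in the negative.
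\end{abstract}

\section{Introduction}

Uniformly hyperbolic diffeomorphisms are not dense \cite{AS}. Pesin's theory \cite{P} needs only that the Lyapunov exponents of an invariant measure be different from zero, and so it is important to know whether zero exponents are exceptional. In several situations they can be removed by a perturbation \cite{SW,BB}. Among volume preserving maps they may persist on a set of invariant tori of positive volume \cite{CS,X}, but this mechanism depends on the preservation of volume. In this paper arbitrary perturbations are allowed.

Let $M$ be a closed connected manifold with normalized volume $\Leb$. An ergodic measure of $f\in\Diff^r(M)$ is \emph{non-hyperbolic} if zero is one of its Lyapunov exponents.

\begin{Def}
The \emph{basin} of an invariant probability measure $\mu$ is the set of points $x$ such that $\frac1n\sum_{i<n}\delta_{f^i(x)}$ converges weakly to $\mu$. The measure is \emph{physical} if its basin has positive volume.
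\end{Def}

Non-hyperbolic measures are abundant. Gorodetski, Ilyashenko, Kleptsyn and Nalsky found them in open sets of skew products \cite{GIKN}, and Kleptsyn and Nalsky in open sets of diffeomorphisms \cite{KN}. D\'\i az and Gorodetski \cite{DG} obtained them in all $C^1$-generic homoclinic classes with saddles of different indices; see \cite{BBD2,CCGWY} for later developments. Measures with all exponents zero exist for the universal $C^1$-diffeomorphisms of \cite{BD} and, along the fibers, for open sets of iterated function systems \cite{BBD1}. In all these works the measure is built from carefully selected orbits, and nothing shows that it is seen by a set of initial conditions of positive volume. Whether zero exponents are typically observable is the content of the following question, which is quoted in \cite{DG} as a motivation.

\begin{Que}[Shub--Wilkinson, {\cite[Question 2]{SW}}]\label{q.sw}
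Let $f$ be generic in $\Diff^r(M)$ and let $\nu$ be a weak limit of the averages $\frac1n\sum_{i=1}^nf^i_*\Leb$. Does almost every ergodic component of $\nu$ have some non-zero exponent? Are all its exponents non-zero?
\end{Que}

We prove that the answer to both parts is negative, and that the failure occurs on an open set.

\begin{Thm}\label{t.main}
There is $d_0$ and, for every $d\ge d_0$, an integer $r_0$ with the following property. Let $\dim M=d$, $r_0\le r\le\infty$ and $\varepsilon>0$. Then there is a non-empty open set $\cO\subset\Diff^r(M)$ such that every $f\in\cO$ has an ergodic physical measure $\mu_f$ all of whose Lyapunov exponents are zero. The basin of $\mu_f$ contains a ball $D$, independent of $f$, with $\Leb(D)>1-\varepsilon$.
\end{Thm}

\noindent{\bf Addendum.} {\it The support $\Lambda_f$ of $\mu_f$ is a Cantor set on which $f$ is conjugate to an adding machine. All points of $D$ are forward asymptotic to one orbit of $\Lambda_f$. The norms of $Df^n(x)$ and of its inverse grow at most polynomially as $n\to+\infty$, uniformly in $x\in\Lambda_f\cup D$.}

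\medskip

By dominated convergence, every weak limit $\nu$ as in Question~\ref{q.sw} satisfies $\nu\ge\Leb(D)\,\mu_f$. This gives:

\begin{Corl}
For every $f\in\cO$, every weak limit of the averages $\frac1n\sum_{i=1}^nf^i_*\Leb$ has an ergodic component of weight greater than $1-\varepsilon$ with no non-zero exponent.
\end{Corl}

Individual maps with non-hyperbolic physical measures are well known. The period doubling attractor of H\'enon maps \cite{CLM} is an example. It has one zero exponent and occurs in codimension one. The wandering domains of \cite{CV,KS,KLNS} exist for dense subsets of Newhouse domains, and they are produced by infinitely many successive perturbations. In Theorem~\ref{t.main} no parameter may be adjusted.

It is natural to look for an infinitely renormalizable map whose renormalizations, and their inverses, remain bounded. Such a map has an adding machine with zero exponents. There are two obstacles to making it robust. Renormalization magnifies the low order terms of a perturbation. Moreover, a perturbation that slightly increases the Jacobian everywhere seems bound to increase the sum of the exponents. Our return maps are long compositions of a few explicit maps, arranged so that they measure the perturbation and compensate for it. A change of the Jacobian, for instance, displaces the orbit to places where the Jacobian is smaller by the right amount. The whole arrangement then has to reappear in the renormalized map.

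Several ideas used here come from elsewhere. A system that suppresses errors by simulating itself is due to G\'acs \cite{G}, in the setting of cellular automata; see also \cite{DRS}. Our self-correcting words are close in spirit to the dynamically corrected gates of \cite{KV}, and errors are detected by infinitesimal rigidity in the sense of Weil \cite{W}. We use Bennett's erasure of intermediate results \cite{Be} and computation by commutators as in \cite{BC}. The realization of prescribed return maps by long compositions of simple maps goes back to Turaev \cite{T}.

\subsubsection*{Open questions and consequences.}

The phenomenon is local and occurs arbitrarily close to the identity.

\begin{Corl}\label{c.id}
For $d$ and $r$ as in Theorem~\ref{t.main}, the identity lies in the closure of an open subset of $\Diff^r(M)$ whose elements have a physical measure with all exponents zero.
\end{Corl}

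The numbers $d_0$ and $r_0$ given by the proof are very large. We say nothing about Question~\ref{q.sw} for small $r$ or in low dimension, and we do not control the orbits that avoid $D$.

\begin{Que}
Does Theorem~\ref{t.main} hold for $r=2$? Can the basin of $\mu_f$ have full volume for all $f$ in an open set?
\end{Que}

Our maps are consistent with the conjecture of \cite{DG} that, open and densely, a diffeomorphism is either uniformly hyperbolic or has a non-hyperbolic measure. We do not settle that conjecture.

\subsubsection*{Organization of the paper.}

In Section~\ref{s.words} we construct words in a finite set of maps of $\RR^d$ which are insensitive to perturbations, provided that all occurrences of a letter are perturbed in the same way. In Section~\ref{s.cycle} we nest these words to get a cycle of maps, indexed by several pointers, which is insensitive to every perturbation that ignores one of the pointers. In Section~\ref{s.program} we choose the cycle so that its return map contains a small copy of the cycle itself, and so that an arbitrary perturbation induces on the copy a sum of perturbations of the previous kind. These facts are combined in Section~\ref{s.final}.

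\subsubsection*{Standing notation}
\begin{itemize}
\item There is one small parameter $\theta$, a negative power of $2$. We put
$$q=\theta^{-3},\qquad \kappa=q^{-100},\qquad \sigma=\kappa\theta,\qquad \rho=q^{-a}.$$
\item The letter $C$ stands for absolute constants, which may change from line to line. The integer $a$ is large compared with all of them. After $a$ we choose, in this order, $d$, $r$, the exponents $p_0$ and $p$ of Sections~\ref{s.final} and \ref{s.program}, and finally $\theta$.
\item The constants implied by $\lesssim$, $O(\cdot)$ and the word ``bounded'' may depend on everything except $\theta$.
\item $B_t$ is the closed ball of radius $t$ centered at $0\in\RR^d$, $(\bfe_i)$ is the standard basis, and $\|\cdot\|_k$ is the $C^k$-norm.
\item For a vector field $X$ we write $P^*X=(DP)^{-1}X\circ P$. Its $m$-jet at $0$ is $j^mX$, and $J^m$ is the space of such jets. The Euler field is $R(x)=x$.
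\end{itemize}

\section{Words that correct their own errors}\label{s.words}

\subsection{Letters, words, and errors}

Let $\bfe_{kl}$ be the matrix units, and let $A$ range over the matrices
$$\bfe_{kl},\qquad (\log2)\,\bfe_{kk},\qquad \tfrac\pi2(\bfe_{kl}-\bfe_{lk})\qquad(k\ne l).$$
The alphabet $\cA$ consists of the maps
$$L_A(x)=e^Ax,\qquad K_{i,A}(x)=e^{x_iA}x,\qquad T_i(x)=x+\theta\bfe_i,$$
where in $K_{i,A}$ the index $i$ does not occur in $A$, of their inverses, and of two more letters,
$$I=\id,\qquad Z=\mathrm{diag}(1,\dots,1,\sigma).$$
All are orientation preserving diffeomorphisms of $\RR^d$. The letter $K_{i,A}$ is the time-one map of the quadratic field $x_iAx$. We write $D_k$ for the letter that doubles $x_k$, and $H=D_1\cdots D_d=2\,\id$.

Words are read from right to left. The \emph{prefixes} of $u=b_n\cdots b_1$ are the maps $u_k=b_k\circ\dots\circ b_1$, $0\le k\le n$. Its \emph{value} is $u_n$, and $u$ is a \emph{loop} if its value is the identity.

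\begin{Def}
A word depending on $\theta$ is \emph{$h$-mild} if each of its prefixes $P$ satisfies $|P(0)|\lesssim h$ and, on every fixed ball,
$$\|DP\|_{r+1}\lesssim1,\qquad\|(DP)^{-1}\|_{r+1}\lesssim\theta^{-C}.$$
\end{Def}

\begin{Lm}\label{l.affine}
Let $L$ lie in a fixed compact subset of $GL^+_d(\RR)$ and $|v|\lesssim\theta$. The map $x\mapsto Lx+v$ is approximated, within any fixed power of $\rho$, by the affine value of a $\theta$-mild word without $Z$ of length $O(\theta^{-1}\log^3q)$. For translations and elementary shears the length is $O(\log^3q)$.
\end{Lm}

\begin{proof}
Write $S_{kl}(t)=1+t\bfe_{kl}$. The shear $S_{kl}(1/2)$ is conjugate to a letter by $D_k$. The identity $[S_{ki}(s),S_{il}(t)]=S_{kl}(st)$, used recursively with $n$ split in halves, gives $S_{kl}(2^{-n})$ as a word of length $O(n^2)$. A prefix contains at most three completed factors at each depth of the recursion. Their coefficients are summable, so the prefixes and their inverses are bounded. Binary expansion now gives $S_{kl}(t)$ for bounded $t$. Its commutator with $T_l$ is the translation by $\theta t\bfe_k$.

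If $T$ is the translation by $\theta t\bfe_i$ and $K=K_{i,A}$, then
\begin{equation}\label{e.comm}
K^{-1}T^{-1}KT=e^{\theta tA}.
\end{equation}
Repeating this $1/\theta$ times we can multiply a coordinate by $2^t$. Finally, $L$ is a product of one such map and boundedly many bounded shears.
\end{proof}

An \emph{error} is a family $e=(e_b)_{b\in\cA}$ of $C^r$ vector fields near $0$. It represents the perturbation $b\circ(\id+e_b)$ of each letter $b$. The first order error of the word $u$ is
$$E_u=\sum_{k=1}^nu_{k-1}^*e_{b_k},\qquad\text{so that}\qquad E_{vu}=E_u+u^*E_v .$$
In this section and the next, norms of fields are taken on small balls around $0$ whose radii do not depend on $\theta$. A vector field $Y$ defines the error $\partial Y(b)=b^*Y-Y$, which comes from a change of coordinates. For this error $E_u=u^*Y-Y$, which vanishes on loops.

We need a slightly more general setting. Suppose that there are two \emph{sites}, each with its own error, $e$ and $e'$. A \emph{move} $s$ leads from the first site to the second, and $s^{-1}$ leads back. Both have value $\id$, and they have their own arbitrary errors. In a word containing moves, each letter receives the error of the current site, and a loop must return to the initial site. We put $\partial Y(s)=Y'-Y$, where $Y$ and $Y'$ are fields attached to the two sites. We write $\|e\|_r$ for the maximal norm of all the errors involved.

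\begin{Prop}\label{p.correct}
Given $m$, there is a positive power $h\ge\theta$ of $\theta$ such that the following holds if $r$ is large. There is a linear map $e\mapsto Y(e)$ into polynomial fields of bounded degree, with $\|Y(e)\|_r\lesssim\theta^{-C}\|e\|_r$. For every $b$ which is a letter or a move, there is an $h$-mild word $W(b)=b\,\ell\,I$ of length $O(\theta^{-2})$, where $\ell$ is a loop, such that for all errors
$$\big|j^m\big(E_{W(b)}-\partial Y(b)\big)\big|\lesssim\rho^{100}\|e\|_r .$$
Here $Y=Y(e)$ and $Y'=Y(e')$. If $b$ is a letter then $W(b)$ contains no moves. Otherwise its only moves are $b^{\pm1}$.
\end{Prop}

The word $W(b)$ does not depend on the error, and the exponents $C$ do not depend on $m$.

\subsection{Errors are detected by loops}

\begin{Lm}\label{l.rigid}
Given $m$, there are $n$, a linear map $Y$ as above, and a bounded list $\cR$ of $\theta$-mild loops of length $O(\theta^{-1})$ such that, for $r>n$ and every letter or move $b$,
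$$|j^m(e_b-\partial Y(b))|\lesssim\theta^{-C}\eta+\rho^{100}\|e\|_r,\qquad\text{where}\quad\eta=\sum_{\ell\in\cR}|j^nE_\ell|.$$
Loops containing moves are needed only if $b$ is a move.
\end{Lm}

\begin{proof}
Write $X\approx0$ if
$$|j^kX|\lesssim\theta^{-C}(\eta+\theta^{n-k}\|e\|_r)\qquad\text{for all }k\le n.$$
All the fields below have $C^{n+1}$-norm $O(\theta^{-C}\|e\|_r)$. So, by Taylor's formula, this relation is preserved by pull-back under prefixes of $\theta$-mild words. We shall subtract from $e$ errors of the form $\partial Y$, which does not change $\eta$, until $e_b\approx0$ for all $b$. The lemma follows by taking $n$ with $\theta^{n-m-C}\le\rho^{100}$.

We put in $\cR$ the loops $I$ and $b^{-1}b$. Whenever we use a relation $u=v$, we add $u^{-1}v$ to $\cR$, so that $E_u\approx E_v$.

\emph{Linear letters.} The group generated by the $L_A$ acts on the finite dimensional space $J^n$ and does not depend on $\theta$. Hence the linear conditions $j^nE_\ell=0$, for all loops in these letters, follow from finitely many of them. We add those loops to $\cR$. A fixed linear projection then gives a cocycle of this group within $O(\eta)$ of the $n$-jets of the errors.

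We use that $H^1(SL_d(\ZZ),V)=0$ for $d\ge3$ and every finite dimensional real representation $V$, see \cite[Chapter IX]{M}. After subtracting some $\partial Y$, the cocycle vanishes on $SL_d(\ZZ)$. The letter $D_k$ conjugates a subgroup of finite index of $SL_d(\ZZ)$ into $SL_d(\ZZ)$. So the value of the cocycle at $D_k$ is invariant under that subgroup, and by Zariski density under $SL_d(\RR)$. It is therefore a multiple of $R$. The multiple does not depend on $k$, since the $D_k$ are conjugate under $SL_d(\ZZ)$. Thus $e_{D_k}\approx(c/d)R$ and $E_H\approx cR$ for some number $c$.

\emph{Quadratic letters.} Let $K=K_{i,A}$, let $X=x_iAx$, and let $K^t$ be the flow of $X$. Since $(K^t)^*R=R-tX$, the relation $KH=HK^2$ gives
$$H^*e_K-e_K-K^*e_K\approx-2cX .$$
Let $X'$ be the quadratic part of $e_K$. The field $\Psi(X')=\int_0^1(K^t)^*X'\,dt$ is annihilated by $H^*-1-K^*$. This operator multiplies terms of degree $k$ by $2^{k-1}-2$ and adds terms of higher degree. Apply it to $e_K-\Psi(X')$, which has no quadratic part. Degrees $0$ and $1$ show that the terms of these degrees are $\approx0$. Degree $2$ gives $c\approx0$. The higher degrees then give $e_K\approx\Psi(X')$.

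In particular, the errors of all the $L_A$ are now $\approx0$. Moreover $K$ commutes with $D'=\prod_{k\ne i}D_k$. So we may replace $X'$ by its $D'$-invariant part, all of whose monomials are divisible by $x_i$.

\emph{Translations.} For $T=T_i$, the relation $HT=T^2H$ gives
$$e_T\approx H^*(e_T+T^*e_T).$$
Let $v_k$ be the term of degree $k$ of $e_T$. The term of degree $k$ on the right is
$$2^kv_k+O\Big(\sum_{k<l\le n}\theta^{l-k}|v_l|+\theta^{n+1-k}\|e\|_r\Big).$$
Descending induction from $k=n$ to $k=1$ shows that $e_T\approx v_0$. Since $T$ commutes with $D'$, and the $T_i$ are conjugate under $SL_d(\ZZ)$, we get $e_{T_i}\approx c'\bfe_i$ with one number $c'$. Subtracting $\partial(c'R/\theta)$ we achieve $e_{T_i}\approx0$. This does not affect the linear letters, and it only adds a multiple of $X$ to $X'$.

\emph{The fields $X'$.} The error of the commutator \eqref{e.comm}, with $t=1$, is $\approx T^*e_K-(e^{\theta A})^*e_K$. The linear part of this field is $\approx\theta\,\partial_iX'+O(\theta^2|X'|)$. The power $1/\theta$ of the commutator equals $L_A$. Hence
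$$\int_0^1(e^{tA})^*\partial_iX'\,dt+O(\theta|X'|)\approx0 .$$
The eigenvalues of $\mathrm{ad}\,A$ are real, or imaginary of modulus at most $\pi$. So the averaging operator is invertible on linear fields. As $X'$ is divisible by $x_i$, we have $|X'|\lesssim|\partial_iX'|$. Therefore $X'\approx0$ and $e_K\approx0$.

\emph{The remaining cases.} The loop $D_d^{\log_2(1/\sigma)}Z$ gives $e_Z\approx0$. If there is a move $s$, add the loops $s^{-1}s$ and $s^{-1}\ell s$, for all the loops $\ell$ above. Then the previous steps apply at both sites. The relations $sH=Hs$ and $sT_i=T_is$ give $H^*e_s\approx e_s$ and $T_i^*e_s\approx e_s$. By the first, $e_s$ is $\approx$ its linear part. By the second, this linear part is $\approx0$.
\end{proof}

\subsection{Producing a prescribed error}

\begin{Lm}\label{l.span}
The jets $j^m(\alpha^*v)$ span $J^m$, where $v$ ranges over the constant fields and $\alpha$ over the words in the letters $L_A^{\pm1}$ and $K_{i,A}^{\pm1}$.
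\end{Lm}

\begin{proof}
The span is invariant under these letters. Taking logarithms of unipotent operators, it is invariant under brackets with $x_l\partial_k$ ($l\ne k$) and $x_ix_l\partial_k$ ($i\ne k,l$). It suffices to show that the Lie algebra generated by these fields contains all monomial fields of degree at least $2$, since their brackets with constant fields span all non-constant monomial fields. For distinct $i,k,l$ we have
$$x_l^2\partial_k=[x_l\partial_i,x_ix_l\partial_k],\qquad x_k^{n+1}\partial_k=[x_k\partial_i,x_ix_k^n\partial_k]+x_ix_k^n\partial_i .$$
This gives all quadratic fields. For a monomial $\mu$ of degree $n\ge2$ and $l\ne k$ we have $[x_lR,\mu\partial_k]=(n-1)x_l\mu\partial_k$. Together with the second identity, this gives the induction step.
\end{proof}

\begin{Lm}\label{l.frames}
Given $m$ and $n$, put $h=\theta^{1/n}$, and let $r$ be large. For every linear map $\Lambda\colon J^n\to J^m$ with $\|\Lambda\|\lesssim\theta^{-C}$ there is a bounded list $\Gamma(\Lambda)$ of $h$-mild words without $Z$, of length $O(\theta^{-2})$, such that for every field $X$
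$$\Big|\,j^m\sum_{\gamma\in\Gamma(\Lambda)}\gamma^*X-\Lambda j^nX\Big|\lesssim\rho^{101}\|X\|_r .$$
\end{Lm}

\begin{proof}
Fix a large $\nu\ge m,n$, and let $\mathcal P$ be the space of polynomial fields of degree at most $\nu$. Let $z$ range over a finite set on which no non-zero element of $\mathcal P$ vanishes identically. Let $\alpha$ range over a finite set of words that suffices in Lemma~\ref{l.span}. Let $B$ range over the signed permutation matrices of determinant $1$; these span all matrices and have sum zero. For numbers $t=t_{z,\alpha,B}\ge1$ consider the maps
$$\gamma(x)=h\big(z+t^{-1}B^{-1}\alpha(x)\big).$$
With $X_h(y)=h^{-1}X(hy)$ we have
$$\gamma^*X=\alpha^*\big[x\mapsto tBX_h(z+t^{-1}B^{-1}x)\big].$$
So the operator $X_h\mapsto j^m\sum\gamma^*X$ from $\mathcal P$ to $J^m$ equals $\Phi(\mathbf t)+\Xi(\mathbf t)$, where $\mathbf t=(t_{z,\alpha,B})$,
$$\Phi(\mathbf t)X_h=\sum t_{z,\alpha,B}\;j^m\alpha^*(BX_h(z)),$$
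and $\Xi$ is continuous and bounded. The linear map $\Phi$ is onto $\mathrm{Hom}(\mathcal P,J^m)$ and vanishes on $\mathbf 1=(1,\dots,1)$. Let $\Phi^+$ be a right inverse.

The operator $\Lambda_h\colon X_h\mapsto\Lambda j^nX$ has norm $O(\|\Lambda\|h^{-n})=O(\theta^{-C})$. Put $\mathbf t=t_0\mathbf 1+\Phi^+y$, where $t_0\lesssim\theta^{-C}$ is large. Brouwer's theorem gives a solution of $y=\Lambda_h-\Xi(\mathbf t)$. We obtain numbers $1\le t\lesssim\theta^{-C}$ for which the required identity is exact on $\mathcal P$. The Taylor remainder of a general field contributes $O(\theta^{-C}h^\nu\|X\|_{\nu+1})$, which is small enough if $\nu$ is large.

It remains to write $\gamma$ as a word. Apply $\alpha$, then $B^{-1}$, the homothety of ratio $\theta/t$, the translation by $\theta z$, and the homothety of ratio $h/\theta$. Using powers of $H$ and Lemma~\ref{l.affine}, we get an $h$-mild word that approximates $\gamma$ within any required power of $\rho$.
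\end{proof}

\subsection{Proof of Proposition~\ref{p.correct}}

By Lemma~\ref{l.rigid} and the Hahn--Banach theorem, applied to each coordinate of $J^m$, there are linear maps $\Lambda_\ell\colon J^n\to J^m$ of norm $O(\theta^{-C})$ such that, for all errors,
$$j^m(e_I+e_b-\partial Y(b))=-\sum_{\ell\in\cR}\Lambda_\ell j^nE_\ell+O(\rho^{100}\|e\|_r).$$
Let $\Gamma_-$ be the list given by Lemma~\ref{l.frames} for the map $j^nX\mapsto-j^mX$. Form the loops
$$\ell_1=\prod_{\ell\in\cR}\ \prod_{\gamma\in\Gamma(\Lambda_\ell)}\gamma^{-1}\ell\gamma,\qquad
u_1=\prod_{\ell\in\cR}\ \prod_{\gamma\in\Gamma(\Lambda_\ell)}\gamma^{-1}\gamma,$$
$$\ell_2=\prod_{\gamma\in\Gamma_-}\gamma^{-1}u_1u_2\gamma,\qquad
u_2=\prod_{\gamma\in\Gamma_-}\gamma^{-1}\gamma .$$
No letters are cancelled in these words. They are $h$-mild, of length $O(\theta^{-2})$, and their errors have norm $O(\theta^{-C}\|e\|_r)$. For any loop $\ell$ we have $E_{\gamma^{-1}\ell\gamma}=E_{\gamma^{-1}\gamma}+\gamma^*E_\ell$. So, up to $O(\rho^{100}\|e\|_r)$,
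$$j^mE_{\ell_1}=j^mE_{u_1}+\sum_\ell\Lambda_\ell j^nE_\ell,\qquad
j^mE_{\ell_2}=j^mE_{u_2}-j^m(E_{u_1}+E_{u_2}).$$
The word $W(b)=b\,\ell_2\ell_1I$ has the required properties. \hfill$\Box$

\section{A cycle with several pointers}\label{s.cycle}

\subsection{Construction of the cycle}

A \emph{program} is a map $\lambda_0\colon\cK_0=\ZZ/n_0\ZZ\to\cA$ with a marked starting position. We also regard it as a word, read from that position. It will be chosen in Section~\ref{s.program}.

Put $j=70$ and $h_0=\theta$. For $i=1,\dots,j$ choose $m_i$ with $h_{i-1}^{m_i}\le\rho^{100}$. Let $h_i\ge h_{i-1}$ and the words $W_i(b)$ be given by Proposition~\ref{p.correct} for $m=m_i$. We fix $r\ge100$ large enough for these $j$ applications.

We define inductively a set $\cK_i$ of values of the \emph{pointer} $k_i$, a permutation $s_i$ of the tuples of pointers which changes only $k_i$, and a map
$$\lambda_i\colon\cK_i\to\cA_i=\cA\cup\{s_0^{\pm1},\dots,s_{i-1}^{\pm1}\}.$$
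The permutations $s_i^{\pm1}$ play the role of moves. Let $s_0$ add one to $k_0$. For $i\ge1$, the set $\cK_i$ consists of
\begin{itemize}
\item the positions in the words $W_i(b)$, $b\in\cA_{i-1}$, where the first positions of these words, which all carry $I$, are identified to one position $o$;
\item the positions in the word $W_i(s_{i-1})$.
\end{itemize}
Let $\lambda_i(k_i)$ be the symbol at the position $k_i$. For $b\in\cA_{i-1}$ let $\pi_b$ be the cyclic permutation that runs through the positions of $W_i(b)$ and then through those of $W_i(s_{i-1})$, and fixes the other positions. Then $s_i$ replaces $k_i$ by $\pi_b(k_i)$, where $b=\lambda_{i-1}(k_{i-1})$. For $i\ge1$ the set $\cK_i$ has at most $q$ elements, and $\cK_i$, $\lambda_i$, $\pi_b$ do not depend on the program.

A \emph{step of level $i$} consists in performing $\lambda_i(k_i)$ and then $s_i$. Here letters act on $\RR^d$ and moves act on the pointers.

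Let $i\ge1$, start with $k_i=o$, and put $b=\lambda_{i-1}(k_{i-1})$. The moves in $W_i(b)$ do not change $k_{i-1}$, and on the positions of $W_i(s_{i-1})$ all the permutations $\pi_{b'}$ agree. So successive steps of level $i$ perform $W_i(b)$, then $W_i(s_{i-1})$, and return to $k_i=o$. Their total effect is one step of level $i-1$.

Let $U_0$ be the tuple in which $k_0$ is the starting position and $k_1=\dots=k_j=o$. Let $\tau$ be the action of a step of level $j$ on the pointers. The orbit of $U_0$ is a cycle
$$\cU=\{U_0,\dots,U_{N-1}\},\qquad N\le n_0q^j,$$
whose elements we call \emph{cells}. For $U\in\cU$ let $g_U$ be the value of $\lambda_j(k_j)$. For $V=U_k$ put
$$P_V=g_{U_{k-1}}\circ\dots\circ g_{U_0},\qquad\text{and put}\qquad P=g_{U_{N-1}}\circ\dots\circ g_{U_0}.$$
Then $P$ is the value of the program. Each $P_V$ is a prefix of the program followed by at most $2j$ prefixes of mild words.

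\subsection{Errors that ignore a pointer}

\begin{Prop}\label{p.cancel}
Let $(e_V)_{V\in\cU}$ be fields with $\|e_V\|_r\le\delta$. Suppose that, for some $i\ge1$, the field $e_V$ is a function of the pointers of $V$ other than $k_i$. Then there are a polynomial field $Y$ of bounded degree, with $\|Y\|_r\lesssim\rho^{-1/2}\delta$, and fields $X_V$ such that
$$\sum_VP_V^*e_V=P^*Y-Y+\sum_VP_V^*X_V,\qquad|D^kX_V(P_V(x))|\lesssim\rho^{99-k/2}\delta\quad(k\le r).$$
Both statements hold near every point $x$ whose images under all prefixes of the program are $O(\theta)$.
\end{Prop}

\begin{proof}
Cut the cycle into the segments that perform one step of level $i$. Consider one of them, and let $y=(k_0,\dots,k_{i-1})$ and $b=\lambda_i(k_i)$ at its beginning. At that moment $k_{i+1}=\dots=k_j=o$.

The pointer $k_i$ influences the other pointers only through the choice of the permutation in $s_{i+1}^{\pm1}$. During the segment, $k_{i+1}$ travels along the cycle $\pi_b$, and each use of $s_{i+1}^{-1}$ merely undoes the preceding $s_{i+1}$. Therefore the letters of the segment, and the successive values of all pointers other than $k_i$, depend only on $(y,b)$. By hypothesis, so does the first order error of the segment. Call this error $e^y_b$, and put $e^y_b=0$ for pairs that do not occur. We have $\|e^y_b\|_r\lesssim\theta^{-Cj}\delta$.

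Regard the tuples $y$ as sites with errors $e^y$, and put $Y_y=Y(e^y)$. The cycle is a concatenation of words $W_i(b)$. By Proposition~\ref{p.correct}, such a word leading from $y$ to $y'$ has error $b^*Y_{y'}-Y_y+X$, where
$$|j^{m_i}X|\lesssim\rho^{99}\delta,\qquad\|X\|_r\lesssim\rho^{-1}\delta .$$
Put $X_V=X$ at the first cell $V$ of the word, and $X_V=0$ at the other cells. The terms containing $Y_y$ telescope, which gives the identity.

At such a first cell, $P_V$ involves only prefixes of words of levels less than $i$, so $|P_V(x)|\lesssim h_{i-1}$. By Taylor's formula and the choice of $m_i$,
$$h_{i-1}^k|D^kX_V(P_V(x))|\lesssim\rho^{99}\delta\qquad(k\le r).$$
It remains to note that $h_{i-1}\ge\rho^{1/2}$.
\end{proof}

\section{A cycle that reproduces itself}\label{s.program}

We take $n_0=(4q^5+5)\,q^{a+4}$, so that $N\le\rho^{-2}$. We identify a cell with a vector in $\{0,\dots,q-1\}^d$. The pointer $k_0$ is written in base $q$ in $a+10$ coordinates, and each other pointer occupies one coordinate. The remaining coordinates, among them $x_d$, are zero. The construction below uses a number of these coordinates that depends only on $a$. This determines $d_0$.

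Number $\cK_i$, $i\ge1$, so that the last position of $W_i(Z)$ is $0$. The program will have $\lambda_0(0)=Z$. Then the zero vector is a cell $U_*$, with $g_{U_*}=Z$. We add an \emph{entrance cell} $\dagger=\bfe_d$, which does not belong to $\cU$, and define
$$\tau(\dagger)=\tau(U_*),\qquad g_\dagger(\zeta)=\theta\bfe_d+\rho^4Z\zeta .$$
For $U\in\cU\cup\{\dagger\}$ let $\varphi_U(\zeta)=\rho\,(U+\kappa\zeta)$.

\begin{Prop}\label{p.program}
For every $p$ and all small $\theta$ there is a program with $\lambda_0(0)=Z$ and the following properties. Here $U\in\cU\cup\{\dagger\}$, $V\in\cU$, and functions of $\zeta$ are considered on $B_3$.
\begin{description}
\item[P1)] $\varphi_{\tau U}^{-1}\circ P\circ\varphi_U=g_U\circ(\id+O(\rho^p))$ in the $C^{r+2}$-norm.
\item[P2)] The prefixes of the program are $O(\theta)$ on $\varphi_U(B_3)$. Moreover $P_V\circ\varphi_U=Q_V\circ S_{V,U}$, where $Q_V$ does not depend on $U$, and
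$$|Q_V(0)|\lesssim h_j,\qquad\|DQ_V\|_{r+1}\lesssim1,\qquad\|(DQ_V)^{-1}\|_{r+1}\le\rho^{-1/2},$$
$$\|S_{V,U}\|_{r+2}\le\rho^{1/2},\qquad\|(DS_{V,U})^{-1}\|_{r+1}\le\rho^{-5/2}.$$
For $U=\dagger$ the last bound is replaced by $\rho^{-7}$.
\item[P3)] For each $V$ and each monomial field $X$ of degree at most $20$, there is $i\ge1$ such that the family $(S_{V,U}^*X)_{U\in\cU}$ is, up to $O(\rho^p)$ in the $C^r$-norm, a function of the pointers of $U$ other than $k_i$.
\item[P4)] The composition of the maps $g_V$, for $V$ from $\tau U_*$ to $U_{N-1}$, sends $\theta\bfe_d+B_{\rho^3}$ into $\varphi_\dagger(B_{1/2})$. On this ball its prefixes take values in $B_{1/2}$, and their first two derivatives and inverse Jacobian matrices are bounded by $\rho^{-C}$.
\end{description}
\end{Prop}

\subsection{Instructions}

We work in coordinates magnified by $1/\rho$. In them, linear letters are unchanged, and the map $K_{i,A}$ is obtained by repeating the letter $K_{i,A}$ exactly $1/\rho$ times. An \emph{entry} is a letter with multiplicity $1$ or $1/\rho$. It occupies $1/\rho$ consecutive positions of the program; in the first case the letter is followed by copies of $I$. There are boundedly many different entries. By Lemma~\ref{l.affine}, a bounded shear, or a translation of size at most $q^{10}$, takes $O(\log^3q)$ entries.

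We write points as $u+\kappa\zeta$, with \emph{digits} $u\in\{0,\dots,q-1\}^d$ and a bounded \emph{deviation} $\zeta$. The effects stated below hold up to errors which, as functions of $\zeta$, are smaller in $C^{r+2}$ than any prescribed power of $\rho$. Prescribing a higher power changes only the implied constants.

The basic identity is the following. Let $S$ add $\Phi(x)$ to $x_i$, where $\Phi$ depends neither on $x_i$ nor on the coordinates occurring in $A$. Then
\begin{equation}\label{e.control}
K_{i,A}^{-1}S^{-1}K_{i,A}S\,(x)=e^{\Phi(x)A}x .
\end{equation}

\emph{Trigonometric shears.} Let $\Phi$ be a real trigonometric polynomial in at most three coordinates other than $x_k$, with $O(q^3)$ terms, bounded frequencies, and coefficients $O(q)$. We can add $\Phi$ to $x_k$ with $O(q^3\log^3q)$ entries. Indeed, pick another coordinate $x_l$, and regard the plane $(x_k,x_l)$ as $\mathbb C$. By \eqref{e.control} with a linear function, we can rotate this plane by the angle $-\xi\cdot x$. Conjugating the translation by $c\in\mathbb C$ with this map adds $c\,e^{\sqrt{-1}\,\xi\cdot x}$. Do this for each term of $\Phi$.

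\emph{Tables.} Let $\phi\colon\{0,\dots,q-1\}^3\to[-q,q]$, and fix a large $n$. There is a polynomial $\Phi$ as above which agrees to order $n$ with the constant $\phi(u)$ at each $u$. To see this, let
$$\psi(t)=\chi(t)\Big(\frac{\sin\pi t}{\pi t}\Big)^{n+3},$$
where the polynomial $\chi$ of degree at most $n$ is chosen so that $\psi(t)=1+O(t^{n+1})$. The function $\psi$ is integrable, vanishes to order $n$ at the non-zero integers, and has a compactly supported Fourier transform. So its $q$-periodization $\psi_q$ is a trigonometric polynomial with $O(q)$ terms and bounded frequencies. Take $\Phi(x)=\sum_u\phi(u)\prod_l\psi_q(x_l-u_l)$. Thus we can add to a coordinate any function of three other digits, with values in $[-q,q]$, without changing anything else.

\emph{Operations on digits.} We can replace a digit $u$ by $\pi(u)$, where the permutation $\pi$ depends on two other digits. Take a zero digit $v$; add $\pi(u)$ to $v$, subtract $\pi^{-1}(v)$ from $u$, add $v$ to $u$, and subtract $u$ from $v$. In particular, we can write any function of two digits into a zero digit, and erase it later by the inverse operation. Additions, subtractions and comparisons of numbers with $a+10$ digits take a bounded number of such operations. So does adding $\pm1$ in place modulo a given number: compute the new value, erase the old one by computing it from the new one, and exchange the two.

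\emph{Operations on deviations.} There is a $1$-periodic trigonometric polynomial equal to $t+O(t^{n+1})$ at $0$. Adding its value at $x_l$ to $x_k$ keeps the digits and adds $\zeta_l$ to $\zeta_k$. So we can apply to $\zeta$ any fixed element of $SL_d(\ZZ)$. In particular, we can move any three components of $\zeta$ to spare coordinates with digit zero, act there, and move them back. In this way we can apply $D_k^{\pm1}$ to $\zeta$. We can also apply $K_{i,A}^{\pm1/2}$ to $\zeta$: multiply the coordinate that holds $\kappa\zeta_i$ by $1/(2\kappa)$, apply the corresponding map $K^{\pm1}$, and divide again.

\emph{Conditional operations.} Let $\epsilon\in\{0,1\}$ be a function of one digit. We can apply $b^\epsilon$ to $\zeta$ for every letter $b\ne Z$.
\begin{itemize}
\item For $T_i^{\pm1}$, add $\pm\kappa\theta\epsilon$ to $x_i$.
\item For $L_A^{\pm1}$, use \eqref{e.control} on spare coordinates, with the table of $\pm\epsilon$.
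\item For $K=K_{i,A}^{\pm1}$, let $O$ be the rotation by $\pi$ in the plane of $x_i$ and a coordinate not occurring in $A$. Then $K^\epsilon=K^{1/2}O^\epsilon K^{-1/2}O^\epsilon$.
\end{itemize}
For $Z$ we use \eqref{e.control} directly on $x_d$, which we multiply $\log_2(1/\sigma)$ times by $2^{-\epsilon}$. If the last digit is $0$, this applies $Z^\epsilon$ to $\zeta$. If the last digit is $1$ and $\epsilon=1$, then, since $\sigma=\kappa\theta$, this digit becomes $0$ and the deviation becomes $\theta\bfe_d+Z\zeta$.

\medskip

By an \emph{instruction} we mean one trigonometric shear, one map \eqref{e.control} with a table, one power of some $D_k$, the letter $Z$, or one of the rescaled maps $K^{\pm1}$ on spare coordinates. An instruction involves at most ten coordinates, apart from the auxiliary ones used inside the words of Lemma~\ref{l.affine}.

\subsection{The program}

Starting from $U+\kappa\zeta$, the program does the following.
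\begin{enumerate}
\item If the last digit is $1$, it multiplies $\zeta$ by $\rho^4$.
\item For each $b\in\cA$, it performs the conditional operation $b$, under the condition $\lambda_j(k_j)=b$.
\item For each $i<j$, it applies $s_i^{\pm1}$ to the digits if $\lambda_j(k_j)=s_i^{\pm1}$. Then it applies $s_j$.
\item It multiplies $\zeta_d$ by $\rho$, multiplies $x_d$ by $1/(\rho\kappa)$, applies the single letter $Z$, multiplies $x_d$ by $\rho/\theta$, and multiplies $\zeta_d$ by $1/\rho$.
\end{enumerate}
Stages 1--3 produce $\tau U+\kappa g_U(\zeta)$, also for $U=\dagger$. On these points stage 4 is the identity. Its purpose is P4.

Everything here is explicit except the move $s_1^{\pm1}$. To perform it we must write $\lambda_0(k_0)$ into a zero digit, use it, and erase it. So the program has to compute its own letters.

Number the possible entries by a bounded set of integers $c$. Reserve a number $u$ with five digits and one more digit $y$. Let $\mathsf B_c$ be a list of entries which adds $c$ to $y$ modulo $q$ if $u=0$, and then subtracts $1$ from $u$ modulo $q^5$. For any table of entries $\mathsf F(0),\dots,\mathsf F(q^5-1)$, the list
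$$\cL=\mathsf B_{\mathsf F(q^5-1)}\cdots\mathsf B_{\mathsf F(1)}\mathsf B_{\mathsf F(0)}$$
adds $\mathsf F(u)$ to $y$ and restores $u$. Our program has the form
$$\mathsf A_4\,\cL\,\mathsf A_3\,\cL\,\mathsf A_2\,\cL\,\mathsf A_1\,\cL\,\mathsf A_0 .$$
Each \emph{block} $\mathsf A_i$ or $\mathsf B_c$ is padded with $I$ to exactly $q^4$ entries. Number the boundedly many blocks by a digit $\beta$. We intend $\mathsf F(\beta q^4+t)$ to be the entry number $t$ of the block $\beta$. The blocks $\mathsf A_i$ are as follows.
\begin{itemize}
\item $\mathsf A_0$ does everything that precedes $s_1^{\pm1}$. From $k_0$ it computes the place of the current block in the program, the number $t$ of the entry in that block, and the position within the entry. If the block has place $v$ in a copy of $\cL$, it sets $u=v$. The first copy of $\cL$ then returns $\mathsf F(v)$.
\item $\mathsf A_1$ determines from these data the number $\beta$ of the current block. It moves $u$ and $y$ to other digits, and sets $u=\beta q^4+t$. The second copy of $\cL$ returns the current entry.
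\item $\mathsf A_2$ obtains $\lambda_0(k_0)$ from this entry and the position within it. It performs the conditional move $s_1^{\pm1}$, erases $\lambda_0(k_0)$, and replaces $y$ by $-y$ modulo $q$. The third copy of $\cL$ makes $y$ zero.
\item $\mathsf A_3$ undoes $\mathsf A_1$ and replaces $y$ by $-y$. The fourth copy of $\cL$ makes $y$ zero.
\item $\mathsf A_4$ erases the auxiliary digits written by $\mathsf A_0$, and completes stages 3 and 4.
\end{itemize}
Each block consists of $O(\log q)$ instructions, hence of fewer than $q^4/2$ entries before padding. We pad $\mathsf A_4$ so that the letter $Z$ of stage 4 is its entry number $q^4/2$, and we count $k_0$ cyclically from this letter. Thus the layout of the program is known in advance.

None of the blocks depends on $\mathsf F$. So we may first construct the blocks, and then \emph{define} $\mathsf F$ as intended, with the entry $I$ at unused arguments. With this choice the program computes its own letters correctly.

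\subsection{Proof of Proposition~\ref{p.program}}

Property P1 holds by construction.

A prefix of the program consists of completed instructions and a part of one more instruction. This part may end inside a word given by Lemma~\ref{l.affine}. We put the unfinished part of that word, together with the prefixes of the words $W_i$, into $Q_V$. The rest, composed with $\varphi_U$, is $S_{V,U}$. Thus $Q_V$ is a composition of at most $2j+1$ prefixes of $h_j$-mild words, and it satisfies P2 because $a$ is large.

Up to negligible errors,
\begin{equation}\label{e.S}
S_{V,U}(\zeta)=\rho\,G\big(u+\kappa\,\omega(\zeta)\big),
\end{equation}
where $u$ and $\omega(\zeta)$ are the digits and the deviation produced by the completed operations, and $G$ is the unfinished one. The map $\omega$ is bounded in $C^{r+2}$. Its inverse Jacobian matrix is $O(\rho^{-1})$ in $C^{r+1}$, or $O(\rho^{-5})$ if $U=\dagger$.

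For a trigonometric shear or a map \eqref{e.control}, the map $G$ is a composition of at most ten maps. One counts here a partial sum of a trigonometric polynomial as one map. On the relevant region, their values and the derivatives of these maps and of their inverses are $O(q^5)$. So the derivatives of order $k$ of $G$ and of $(DG)^{-1}$ are $O(q^{50(k+1)})$. Each differentiation in $\zeta$ brings a factor $\kappa=q^{-100}$. Therefore
$$\|S_{V,U}\|_{r+2}\lesssim\rho\,q^C,\qquad\|(DS_{V,U})^{-1}\|_{r+1}\lesssim\rho^{-2}q^C,$$
with an additional factor $\rho^{-4}$ in the second bound for $U=\dagger$. The other instructions satisfy the same bounds directly, since the coordinate that they enlarge remains bounded. In stage 4 this is the reason for first multiplying $\zeta_d$ by $\rho$. This proves P2.

Now let $U\in\cU$. In \eqref{e.S}, the map $\omega$ depends only on $k_j$. Each digit of $u$ depends only on $k_0$, $k_j$ and at most two more pointers of $U$. Indeed, at most one of the conditional moves is performed. So the new value of $k_i$, $i<j$, is a function of $k_{i-1},k_i,k_j$, and the new value of $k_j$ is a function of $k_{j-2},k_{j-1},k_j$. The auxiliary digits hold such values or functions of $k_0$ and $k_j$. The map $G$ involves at most ten coordinates, and the monomial $X$ at most twenty more. Hence $S_{V,U}^*X$ depends on at most $61$ of the pointers $k_1,\dots,k_{70}$. This proves P3.

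The cells after $U_*$ perform the part of stage 4 that follows $Z$. In the magnified coordinates the ball in P4 is $(\theta/\rho)\bfe_d+B_{\rho^2}$. After $x_d$ is multiplied by $\rho/\theta$, its points have digits $\bfe_d=\dagger$ and deviation $O(\rho^2/\kappa)$. After the last operation the deviation is $O(\rho/\kappa)$. In the original coordinates the prefixes of this part of the program are $O(\theta)$ on the ball, and the bounds on derivatives are obtained as above. This proves P4. \hfill$\Box$

\section{Final construction}\label{s.final}

\subsection{A class of systems invariant under renormalization}

We write $C'$ for exponents that may depend on $d$ and $r$. Let $\delta=\rho^{p_0}$, where $p_0$ is large compared with them. Fix a program given by Proposition~\ref{p.program} with $p=2p_0$.

A \emph{system} is a family of $C^r$ maps
$$F_U=g_U\circ(\id+e_U)\colon B_1\to B_3,\qquad U\in\cU\cup\{\dagger\}.$$
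It belongs to the class $\cS$ if $\|e_\dagger\|_r\le\delta^{1/2}$ and, for $U\in\cU$,
$$e_U=e^0_U+\sum_{i=1}^je^i_U,\qquad\|e^0_U\|_r\le\rho^{10}\delta,\qquad\|e^i_U\|_r\le\delta,$$
where for $i\ge1$ the field $e^i_U$ is a function of the pointers other than $k_i$. There is no structural condition on $e^0$. So $\cS$ contains a $C^r$-neighborhood of the system $(g_U)$.

\begin{Prop}\label{p.renorm}
For every $F\in\cS$ there are charts $\psi_U=(\id+Y)\circ\varphi_U\colon B_3\to B_1$, with disjoint images, such that the following holds.
\begin{description}
\item[R1)] The maps $F'_U=\psi_{\tau U}^{-1}\circ F_{U_{N-1}}\circ\dots\circ F_{U_0}\circ\psi_U$ form a system in $\cS$.
\item[R2)] For $0\le k<N$, the map $\Pi_{k,U}=F_{U_{k-1}}\circ\dots\circ F_{U_0}\circ\psi_U$ sends $B_1$ into $B_1$, with $\|D\Pi_{k,U}\|\le1/2$ and $\|(D\Pi_{k,U})^{-1}\|\le\rho^{-8}$.
\item[R3)] The map $F_{U_{N-1}}\circ\dots\circ F_{\tau U_*}\circ F_\dagger$ sends $B_1$ into $\psi_\dagger(B_1)$. Its partial compositions take values in $B_1$, and their Jacobian matrices and the inverses of these are bounded by $\rho^{-C'}$.
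\end{description}
\end{Prop}

\begin{proof}
Apply Proposition~\ref{p.cancel} to each $e^i$, $i\ge1$, and let $Y$ be the sum of the resulting fields. Write $P_{V,U}=P_V\circ\varphi_U$. For $U\in\cU$, property P2 gives
\begin{equation}\label{e.tame}
\|DP_{V,U}\|_{r+1}\lesssim\rho^{1/2},\qquad\|(DP_{V,U})^{-1}\|_{r+1}\lesssim\rho^{-3}.
\end{equation}

\emph{Linearization.} Define $\hat e_V$ on $B_2$ by
$$\id+\hat e_V=P_{V,U}^{-1}\circ(\id+e_V)\circ P_{V,U}.$$
In the same way, conjugate $\id+Y$ by $\varphi_U$, and $(\id+Y)^{-1}$ by $P\circ\varphi_U$. Then $F'_U$ is the composition of these $N+2$ maps close to the identity, followed by $\varphi_{\tau U}^{-1}\circ P\circ\varphi_U$. Since $P_{V,U}$ is controlled in $C^{r+2}$,
$$\hat e_V=P_{V,U}^*e_V+O(\rho^{-C'}\delta^2)\qquad\text{in }C^r.$$
In particular, all partial compositions are within $\rho^{-C'}\delta$ of the identity in $C^r$, also for $U=\dagger$. With P1 and P2, this gives R2 and the required bound on $e'_\dagger$. The same argument, with P4, gives R3.

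Let now $U\in\cU$. To linearize the composition without losing a derivative, split $e_V$ into its Taylor polynomial of degree $r-1$ at $P_{V,U}(0)$ and a remainder. By \eqref{e.tame}, the pull-back of the polynomial has $C^{r+1}$-norm $O(\rho^{-3}\delta)$. The pull-back of the remainder has $C^r$-norm $O(\rho^{r/2-3}\delta)$. So each of the $N+2$ factors has the form $\id+v+w$, with
$$\|v\|_{r+1}\le\rho^{-C'}\delta,\qquad\|w\|_r\le\rho^{30}\delta .$$
Their composition is $\id+\sum v+O(N^2\rho^{-C'}\delta^2+N\rho^{30}\delta)$ in $C^r$. Using P1 and $N\le\rho^{-2}$, we conclude that $F'_U=g_U\circ(\id+e'_U)$, where
$$e'_U=\varphi_U^*\Big(\sum_VP_V^*e_V+Y-P^*Y\Big)+O(\rho^{20}\delta)\qquad\text{in }C^r .$$

\emph{The errors $e^i$, $i\ge1$.} By Proposition~\ref{p.cancel}, these errors and $Y$ together contribute a sum of at most $jN$ fields $P_{V,U}^*X_V$. By the chain rule and \eqref{e.tame}, $\|X_V\circ P_{V,U}\|_r\lesssim\rho^{99}\delta$. The total contribution is $O(\rho^{94}\delta)$.

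\emph{The error $e^0$.} We have $P_{V,U}^*e^0_V=S_{V,U}^*(Q_V^*e^0_V)$. The field $Q_V^*e_V^0$ does not depend on $U$, and its $C^r$-norm near $0$ is $O(\rho^{19/2}\delta)$. Expand it at $0$ to degree $20$. By P2, the remainders contribute
$$O\big(N\rho^{-5/2}\rho^{21/2}\rho^{19/2}\delta\big)=O(\rho^{15}\delta).$$
The norms of the pull-backs of all the monomials add up to
$$O\big(N\rho^{-5/2}\rho^{19/2}\delta\big)=O(\rho^5\delta).$$
By P3, each of these pull-backs is, up to a negligible error, independent of some pointer $k_i$ of $U$, $i\ge1$. Assign it to $(e')^i$.

Everything else has norm $O(\rho^{15}\delta)$, and we assign it to $(e')^0$. For small $\theta$ the system $F'$ belongs to $\cS$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main} and of the Addendum}

Fix $\theta$. We take for $r_0$ the integer $r$ fixed in Section~\ref{s.cycle}. It is enough to find a $C^\infty$ diffeomorphism $f_0$ such that the conclusions hold in a $C^r$-neighborhood of it.

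Inside an embedded open ball of $M$, choose a closed ball $D$ with $\Leb(D)>1-\varepsilon$. In the same open ball choose positively oriented smooth charts $\Phi_U\colon B_3\to M$, $U\in\cU\cup\{\dagger\}$, whose images are disjoint from each other and from $D$. Define
$$f_0\circ\Phi_U=\Phi_{\tau U}\circ g_U\qquad\text{on }B_1,$$
and let $f_0$ embed $D$ in $\Phi_\dagger(B_{1/2})$, preserving orientation. Only $U_*$ and $\dagger$ have the same successor, and $Z(B_1)$ is disjoint from $g_\dagger(B_1)$. So $f_0$ is an orientation preserving embedding of finitely many disjoint closed balls. By the disc theorem it extends to a $C^\infty$ diffeomorphism of $M$ supported in the open ball.

Let $f$ be $C^r$-close to $f_0$. Then $f(D)\subset\Phi_\dagger(B_1)$, and the maps $F^0_U=\Phi_{\tau U}^{-1}\circ f\circ\Phi_U$ form a system in $\cS$. Iterating Proposition~\ref{p.renorm}, we get systems $F^n\in\cS$ and maps $\psi^n_U$, $\Pi^n_{k,U}$. Put $\Phi^0_U=\Phi_U$ and $\Phi^{n+1}_U=\Phi^n_{U_0}\circ\psi^n_U$. By induction,
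$$f^{N^n}\circ\Phi^n_U=\Phi^n_{\tau U}\circ F^n_U\qquad\text{on }B_1 .$$
For $t=\sum_{i<n}t_iN^i$, with $0\le t_i<N$, and for every $U\in\cU\cup\{\dagger\}$, we also have
\begin{equation}\label{e.tower}
f^t\circ\Phi^n_U=\Phi_{U_{t_0}}\circ\Pi^0_{t_0,U_{t_1}}\circ\Pi^1_{t_1,U_{t_2}}\circ\dots\circ\Pi^{n-1}_{t_{n-1},U}\qquad\text{on }B_1 .
\end{equation}

\emph{The adding machine.} For an $N$-adic integer $\mathbf t=\sum_{i\ge0}t_iN^i$, let $\Delta_n(\mathbf t)$ be the image of $B_1$ under the map \eqref{e.tower} with $U=U_{t_n}$. By R2 these sets are nested, with diameters $O(2^{-n})$. They shrink to a point $\pi(\mathbf t)$, which depends continuously on $\mathbf t$.

If $\mathbf t\ne-1$, then $f(\Delta_n(\mathbf t))=\Delta_n(\mathbf t+1)$ for large $n$. By continuity, $f(\pi(\mathbf t))=\pi(\mathbf t+1)$ for all $\mathbf t$. Suppose that two $N$-adic integers first differ at the digit $n$. After we subtract their common lower part, their images lie in two different sets $\Phi^n_U(B_1)$, and these sets are disjoint. So $\pi$ is injective.

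Thus $\pi$ conjugates the adding machine with the restriction of $f$ to a Cantor set $\Lambda_f$. This set carries a unique invariant probability measure $\mu_f$, and all its points lie in the basin of $\mu_f$.

\emph{The exponents.} By R2, the Jacobian matrices of the maps \eqref{e.tower} and their inverses are $O(\rho^{-8n})$. Let $x\in\Lambda_f$ and $N^{n-1}\le t<N^n$. Near $x$, the map $f^t$ is the composition of the inverse of a map \eqref{e.tower}, at most one map $F^n_U$ with $U\in\cU$, and another map \eqref{e.tower}. Hence
$$\|Df^t(x)^{\pm1}\|\lesssim\rho^{-16n},$$
which is bounded by a fixed power of $t$, up to a constant. So all the Lyapunov exponents of $\mu_f$ vanish.

\emph{The basin.} Let $x\in\Phi_\dagger(B_1)$. By R3 there are times $0=\vartheta_0<\vartheta_1<\cdots$, independent of $x$, such that
$$f^{\vartheta_n}(x)\in\Phi^n_\dagger(B_1),\qquad\vartheta_{n+1}-\vartheta_n\in\{N^n,2N^n,\dots,N^{n+1}\}.$$
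They converge to an $N$-adic integer $\vartheta$, with $\vartheta\equiv\vartheta_n$ modulo $N^n$.

Let $\vartheta_n\le t<\vartheta_{n+1}$, with $n\ge1$. Again by R3, we have $f^t(x)\in f^{t'}(\Phi^n_U(B_1))$ for some $U$, where $t'$ is the residue of $t-\vartheta$ modulo $N^n$. By \eqref{e.tower}, this set is contained in $\Delta_{n-1}(t-\vartheta)$. So the orbit of $x$ is asymptotic to that of $\pi(-\vartheta)$, and $x$ lies in the basin of $\mu_f$.

Moreover, $Df^t(x)$ is a product of $O(n)$ matrices which, together with their inverses, are bounded independently of $n$, by R2 and R3. Since $t\ge N^{n-1}$, the growth is again polynomial. As $f(D)\subset\Phi_\dagger(B_1)$, this completes the proof. \hfill$\Box$

\subsection{Proof of Corollary~\ref{c.id}}

Turaev \cite{T} proved the following, for $d\ge2$ and finite $r$. Every orientation preserving $C^r$ embedding of the closed unit ball in $\RR^d$ is a $C^r$-limit of maps $\Psi^{-1}\circ g^k\circ\Psi$, where $\Psi$ is a $C^r$ chart and $g$ is a map of a ball that is as $C^r$-close to the identity as we wish.

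Apply this to the restriction of $f_0$ to a closed ball containing its support. Extend $g$ to a diffeomorphism of $M$ close to the identity, which we may assume to be $C^\infty$. The proof of Theorem~\ref{t.main} uses only the restriction of the map to the cells. So it applies to $\tilde g^k$ for every $\tilde g$ close to $g$, and gives a physical measure $\mu$ of $\tilde g^k$ with zero exponents. Then $\frac1k\sum_{i<k}\tilde g^i_*\mu$ is a physical measure of $\tilde g$ with zero exponents. The case $r=\infty$ follows by letting $r$ grow. \hfill$\Box$

\begin{thebibliography}{CCGWY}

\bibitem[AS]{AS} R. Abraham, S. Smale, Nongenericity of $\Omega$-stability, \emph{Proc. Sympos. Pure Math.} 14 (1970).

\bibitem[BB]{BB} A. Baraviera, Ch. Bonatti, Removing zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem[Be]{Be} C. H. Bennett, Logical reversibility of computation, \emph{IBM J. Res. Develop.} 17 (1973).

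\bibitem[BC]{BC} M. Ben-Or, R. Cleve, Computing algebraic formulas using a constant number of registers, \emph{SIAM J. Comput.} 21 (1992).

\bibitem[BBD1]{BBD1} J. Bochi, Ch. Bonatti, L. J. D\'\i az, Robust vanishing of all Lyapunov exponents for iterated function systems, \emph{Math. Z.} 276 (2014).

\bibitem[BBD2]{BBD2} J. Bochi, Ch. Bonatti, L. J. D\'\i az, Robust criterion for the existence of nonhyperbolic ergodic measures, \emph{Comm. Math. Phys.} 344 (2016).

\bibitem[BD]{BD} Ch. Bonatti, L. J. D\'\i az, On maximal transitive sets of generic diffeomorphisms, \emph{Publ. Math. IH\'ES} 96 (2002).

\bibitem[CLM]{CLM} A. de Carvalho, M. Lyubich, M. Martens, Renormalization in the H\'enon family, I: universality but non-rigidity, \emph{J. Stat. Phys.} 121 (2005).

\bibitem[CCGWY]{CCGWY} C. Cheng, S. Crovisier, S. Gan, X. Wang, D. Yang, Hyperbolicity versus non-hyperbolic ergodic measures inside homoclinic classes, \emph{Ergodic Theory Dynam. Systems} 39 (2019).

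\bibitem[CS]{CS} C.-Q. Cheng, Y.-S. Sun, Existence of invariant tori in three-dimensional measure-preserving mappings, \emph{Celestial Mech. Dynam. Astronom.} 47 (1990).

\bibitem[CV]{CV} E. Colli, E. Vargas, Non-trivial wandering domains and homoclinic bifurcations, \emph{Ergodic Theory Dynam. Systems} 21 (2001).

\bibitem[DG]{DG} L. J. D\'\i az, A. Gorodetski, Non-hyperbolic ergodic measures for non-hyperbolic homoclinic classes, \emph{Ergodic Theory Dynam. Systems} 29 (2009); arXiv:0804.1796.

\bibitem[DRS]{DRS} B. Durand, A. Romashchenko, A. Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012).

\bibitem[G]{G} P. G\'acs, Reliable cellular automata with self-organization, \emph{J. Stat. Phys.} 103 (2001).

\bibitem[GIKN]{GIKN} A. Gorodetski, Yu. Ilyashenko, V. Kleptsyn, M. Nalsky, Nonremovable zero Lyapunov exponents, \emph{Funct. Anal. Appl.} 39 (2005).

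\bibitem[KV]{KV} K. Khodjasteh, L. Viola, Dynamically error-corrected gates for universal quantum computation, \emph{Phys. Rev. Lett.} 102 (2009).

\bibitem[KLNS]{KLNS} S. Kiriki, X. Li, Y. Nakano, T. Soma, Non-existence of Lyapunov exponents in the Newhouse domain, arXiv:2604.10913.

\bibitem[KS]{KS} S. Kiriki, T. Soma, Takens' last problem and existence of non-trivial wandering domains, \emph{Adv. Math.} 306 (2017).

\bibitem[KN]{KN} V. Kleptsyn, M. Nalsky, Persistence of nonhyperbolic measures for $C^1$-diffeomorphisms, \emph{Funct. Anal. Appl.} 41 (2007).

\bibitem[M]{M} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem[P]{P} Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).

\bibitem[SW]{SW} M. Shub, A. Wilkinson, Pathological foliations and removable zero exponents, \emph{Invent. Math.} 139 (2000).

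\bibitem[T]{T} D. Turaev, Maps close to identity and universal maps in the Newhouse domain, \emph{Comm. Math. Phys.} 335 (2015).

\bibitem[W]{W} A. Weil, Remarks on the cohomology of groups, \emph{Ann. of Math.} 80 (1964).

\bibitem[X]{X} Z. Xia, Existence of invariant tori in volume-preserving diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 12 (1992).

\end{thebibliography}

\end{document}
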